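\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Rational points near manifolds with vanishing curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the expected asymptotic formula for the number of rational points near a $C^2$ manifold whose second fundamental form spans the normal space. No Hessian determinant is required to be nonzero. This settles a conjecture of Huang for hypersurfaces, and for $2$-nondegenerate manifolds of every codimension. For hypersurfaces of a given finite type we obtain the sharp error term, up to $\eps$ in the exponent. As a consequence, we confirm the dimension formula conjectured by Beresnevich and Yang for analytic hypersurfaces. All of these results come from one estimate that is uniform in both the manifold and the lattice.
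\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^m$ be a half-open axis-parallel cube of side at most $1$, and let $\phi:\overline K\to\R^c$ be a $C^2$ map. For $Q\ge1$ and $0\le\delta\le1$, the rational points near the graph of $\phi$ are counted by
\[
N(Q,\delta)=\#\{(q,a,b)\in\Z\times\Z^m\times\Z^c:\ 0<q\le Q,\ a/q\in K,\ |q\phi(a/q)-b|_\infty\le\delta\}.
\]
The same conditions on real $(q,a,b)$ define a region of volume
\[
V(Q,\delta)=\frac{|K|}{m+1}(2\delta)^cQ^{m+1}.
\]
This paper has two aims. The first is to show that $N\sim V$ for $\delta\ge Q^{-1/c+\eps}$ whenever the second derivatives of $\phi$ span $\R^c$. The second is to measure how much is lost at the flat points of a hypersurface. The precise statements are Theorems \ref{thm_conj} and \ref{thm_flat}.

\subsection{Background}
Planar curves with nonzero curvature are well understood through the work of Huxley \cite{Hux}, Vaughan and Velani \cite{VV}, and Huang \cite{H15}. In higher dimensions, Beresnevich \cite{Ber} proved a lower bound of the right order for analytic nondegenerate manifolds when $\delta^cQ$ is large. Huang \cite{H20} then obtained the asymptotic formula for $\delta\ge Q^{-1+\eps}$ on sufficiently smooth hypersurfaces with nonzero Gaussian curvature. His proof moves between the hypersurface and its dual by stationary phase, so it needs an invertible Hessian. He conjectured that much less curvature is enough.

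\begin{defn}
The map $\phi$ is \emph{$\ell$-nondegenerate} at $x$ if its partial derivatives at $x$ of orders $2,\dots,\ell$ span $\R^c$.
\end{defn}

Thus $2$-nondegeneracy says that the Hessians $D^2\phi_1(x),\dots,D^2\phi_c(x)$ are linearly independent. For a hypersurface, it says that at least one principal curvature is nonzero.

\begin{conj}[Huang \cite{H20,H24}]\label{conj}
Let $\phi$ be smooth and $\ell$-nondegenerate on $\overline K$, where $\ell\le c+1$. Then for every $\eps>0$ we have $N(Q,\delta)\sim V(Q,\delta)$ as $Q\to\infty$ with $\delta\ge Q^{-1/c+\eps}$.
\end{conj}

The earlier results known to us either assume much more or give a shorter range. Schindler and Yamagishi \cite{SY} treated manifolds for which every nontrivial linear combination of the Hessians is invertible, and Srivastava \cite{Sri} improved their bounds. Under that strong hypothesis one can even pass below $Q^{-1/c}$ when $c\geq2$. Munkelt \cite{Mun} allowed some corank, with weaker exponents. Srivastava and Technau \cite{ST} allowed a hypersurface to have one isolated flat point of homogeneous type, with nonzero Gaussian curvature elsewhere. General nondegenerate manifolds were studied by Beresnevich and Yang \cite{BY} and by Schindler, Srivastava and Technau \cite{SST}, for considerably larger $\delta$. In particular, these works leave Conjecture \ref{conj} open for surfaces in $\R^3$ with parabolic points.

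\subsection{Main results}

\begin{thm}[Conjecture \ref{conj} for $\ell=2$]\label{thm_conj}
Let $\phi$ be $C^2$ and $2$-nondegenerate on $\overline K$. Then for every $\eps>0$, $Q\ge1$ and $0\le\delta\le1$,
\begin{equation}\label{eq_main}
|N(Q,\delta)-V(Q,\delta)|\lesssim_{\phi,\eps}Q^{m+\eps}(1+\delta^cQ)^{\frac c{c+1}}.
\end{equation}
In particular, $N\sim V$ for $\delta\ge Q^{-1/c+\eps}$, and $N\lesssim_{\phi,\eps}\delta^cQ^{m+1}+Q^{m+\eps}$ for all $\delta$.
\end{thm}

When $c=1$, this is the whole of Conjecture \ref{conj}. Two elementary examples on $K=[0,1)^m$ show the limits of the statement.

First, let $c\le m$ and $\phi=(x_1^2,x_1x_2,\dots,x_1x_c)$. The points with $a_1=0$ and $b=0$ give $N\gtrsim Q^m$, so the exponent $1/c$ cannot be increased.

Second, let $\phi=(x_1^2,x_1^3,\dots,x_1^{c+1})$. The points with $b=0$ and $0\le a_1<(\delta q)^{1/2}$ give $N\gtrsim\delta^{1/2}Q^{m+1/2}$. This is much larger than $V$ if $\delta=o(Q^{-1/(2c-1)})$. Hence Conjecture \ref{conj} cannot hold as stated for any $c\ge2$, and it already fails for $\ell=3$, $c=2$. We do not claim these examples as new.

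The next theorem allows all principal curvatures to vanish.

\begin{thm}[Smooth hypersurfaces]\label{thm_flat}
Let $c=1$ and $\phi\in C^\infty(\overline K)$. Let $\eps>0$, $Q\ge1$ and $0\le\delta\le1$.
\begin{enumerate}
\item For every $L\ge1$ and $Q^{-L}\le\sigma\le1$,
\begin{equation}\label{eq_flat}
|N-V|\lesssim Q^{m+1+\eps}\Big(\frac{\delta}{Q\sigma}\Big)^{\frac12}+Q^{m+\eps}+Q^{m+1}\big|\{x\in K:|D^2\phi(x)|\le\sigma\}\big|.
\end{equation}
The constant depends only on $K,\eps,L$ and a bound for finitely many derivatives of $\phi$. It is therefore uniform over polynomials of bounded degree with bounded coefficients.
\item If $\phi$ is $k$-nondegenerate on $\overline K$ for some $k\ge2$, then
\begin{equation}\label{eq_type}
|N-V|\lesssim_{\phi,\eps}Q^{m+1+\eps}(\delta/Q)^{1/k}+Q^{m+\eps}.
\end{equation}
In particular, $N\sim V$ for $\delta\ge Q^{-\frac1{k-1}+\eps}$.
\end{enumerate}
\end{thm}

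For $\phi=x_1^k$, the points with $b=0$ and $0\le a_1\le q(\delta/Q)^{1/k}$ show that neither term in \eqref{eq_type} can be lowered by a power of $Q$. They also show that the exponent $1/(k-1)$ is sharp.

These counts have a standard application. Put $n=m+c$. For a decreasing function $\Psi$ tending to $0$, let $\mathcal S(\Psi)$ be the set of $z\in\R^n$ such that $|qz-p|_\infty<\Psi(q)$ for infinitely many $(q,p)\in\mathbb N\times\Z^n$.

\begin{cor}\label{cor_dim}
Let $\mathcal M$ be the graph of a real-analytic map $\phi$ on a connected open subset of $\R^m$, and suppose that $\phi$ is $2$-nondegenerate at some point. If $s>mc/(c+1)$ and $\sum_q q^n(\Psi(q)/q)^{s+c}<\infty$, then $\mathcal H^s(\mathcal M\cap\mathcal S(\Psi))=0$. Moreover,
\begin{equation}\label{eq_dim}
\dim_H\big(\mathcal M\cap \mathcal S(q^{-\tau})\big)=\frac{n+1}{\tau+1}-c\qquad\text{for }\ \frac1n\le\tau<\frac1c.
\end{equation}
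\end{cor}

The lower bound in \eqref{eq_dim} is due to Beresnevich \cite{Ber}. Beresnevich and Yang \cite{BY} proved equality for $\tau$ close to $1/n$, and conjectured it in this whole range for nondegenerate manifolds. When $c=1$, our hypothesis only says that $\mathcal M$ is not contained in a hyperplane.

All of the above follows from a uniform estimate, which needs some notation. Let $d=1+m+c$. For a lattice $\Lambda\subset\R^d$ and $1\le j\le d$, let $\alpha_j(\Lambda)$ be the maximum of $1/\det W$ over sublattices $W$ of rank $j$. Here $\det W$ is the covolume of $W$ in its span. Put
\[
\alpha_0=1,\qquad \alpha=\max_{0\le j\le d}\alpha_j,\qquad\alpha_+=\max_{1\le j\le d}\alpha_j.
\]
For $\xi=(\xi_0,\xi',\xi'')\in\R\times\R^m\times\R^c$, write $P_\xi(x)=\xi_0+\xi'\cdot x+\xi''\cdot\phi(x)$. Define $d\times d$ matrices by
\begin{gather*}
U_\phi(x)\xi=(P_\xi(x),\nabla P_\xi(x),\xi''),\qquad \Delta(s_0,s_1,s_2)=\operatorname{diag}(s_0,s_1I_m,s_2I_c),\\
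A_r=r^{-\frac{2c}{c+1}}\Delta(1,r,r^2).
\end{gather*}

\begin{thm}[Uniform lattice theorem]\label{thm_uniform}
Let $\mathcal F$ be a compact subset of $C^2([0,1]^m,\R^c)$ whose members are $2$-nondegenerate at every point. Then for every $\eps>0$, $\psi\in\mathcal F$, $0<r\le1$ and every lattice $\Lambda\subset\R^d$,
\[
\int_{[0,1]^m}\alpha\big(A_rU_\psi(y)\Lambda\big)\,dy\lesssim_{\mathcal F,\eps}r^{-\eps}\alpha(\Lambda).
\]
\end{thm}

\subsection{Main idea of proof}
The treatment of flat points comes from Li and Yang's proof of decoupling for smooth surfaces in $\R^3$ \cite{LY}, and our induction on scales resembles theirs. They pass to Taylor polynomials on squares of side $\delta^\eps$, separate a curved part from a flat part, rescale each piece to unit size, and induct on scales in steps of a large constant $M$. The scheme works because their estimate is uniform over a class that rescaling preserves.

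\subsubsection{Putting the lattice into the class}
Rescaling destroys $\Z^d$, so the class must contain all lattices. The counting error over a small cap is bounded in terms of $\alpha_+$ of a single lattice. The matrices that produce this lattice are essentially those of \cite{Ber,BY}. Theorem \ref{thm_uniform} bounds the average over all caps, in a form that survives rescaling.

\subsubsection{One step of the induction}
At a small scale the manifold is nearly quadratic. For a quadratic map we show that refining the scale by $M$ increases the reciprocal covolume of any fixed sublattice by at most $(\log M)^2$ on average. This uses only the linear independence of the Hessians. We pass from one sublattice to all of them with the inequalities of Eskin, Margulis and Mozes \cite{EMM}, and then iterate. Iterating on Taylor approximations goes back at least to Pramanik and Seeger \cite{PS}, and Khalil \cite{Kh} iterated inequalities of this type along curves.

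\subsubsection{Flat points}
After Taylor approximation, we cover the set where the Hessian is not too small by cubes on which it has constant size. The number of cubes of each size is bounded uniformly over polynomials. Each cube is rescaled, and Theorem \ref{thm_uniform} is applied to the resulting distorted lattice.

\subsection{Open problems}
\begin{enumerate}
\item What is the correct range of $\delta$ when $c\ge2$ and derivatives of order three or more are needed to span $\R^c$? Our argument does not address this case.
\item The exponent $1/k$ in \eqref{eq_type} is sharp for the class of $k$-nondegenerate hypersurfaces. What is the best exponent for an individual hypersurface?
\end{enumerate}

\subsection{Notation}
\begin{enumerate}
\item We write $X\lesssim Y$ if $X\le CY$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. Constants may always depend on $m$ and $c$. Our counting estimates are trivial for bounded $Q$, so we assume that $Q$ is large.
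\item Cubes are half-open and axis-parallel. For a cube $B\subset K$, the quantities $N(B)$ and $V(B)$ are defined with $B$ in place of $K$, and $E(B)=N(B)-V(B)$. All three are additive in $B$.
\item Matrices act on $\bigwedge^j\R^d$ in the usual way. The covolume of a sublattice is the Euclidean norm of the wedge product of a basis. Hence, for invertible $g$ and $T\ge1$,
\begin{equation}\label{eq_distort}
\alpha_j(g\Lambda)\le\|g^{-1}\|^j\alpha_j(\Lambda),\qquad \alpha_+(T\Lambda)\le T^{-1}\alpha(\Lambda).
\end{equation}
\end{enumerate}

{\it Outline of the paper.} Sections \ref{sec_conj} and \ref{sec_flat} deduce the other results from Theorem \ref{thm_uniform}. Section \ref{sec_ingredients} states the two ingredients of that theorem, and Section \ref{sec_uniform} proves it. The calculation for quadratic maps is postponed to Section \ref{sec_quadratic}. Section \ref{sec_appendix} collects facts from the geometry of numbers.

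\section{Proof of the conjecture}\label{sec_conj}

In this section and the next, we assume Theorem \ref{thm_uniform}.

\subsection{Rescaling}
For a cube $B=x_B+r[0,1)^m$ and $\mu>0$, put
\[
\phi_{B,\mu}(y)=\mu^{-1}\big(\phi(x_B+ry)-\phi(x_B)-rD\phi(x_B)y\big).
\]
Given $\xi$, let $\zeta=\Delta(1,r,\mu)U_\phi(x_B)\xi$. Then
\[
P_\xi(x_B+ry)=\zeta_0+\zeta'\cdot y+\zeta''\cdot\phi_{B,\mu}(y).
\]
Together with its derivative in $y$, this identity gives
\begin{equation}\label{eq_cocycle}
\Delta(1,r,\mu)\,U_\phi(x_B+ry)=U_{\phi_{B,\mu}}(y)\,\Delta(1,r,\mu)\,U_\phi(x_B).
\end{equation}
Taking $\mu=r^2$ and using $A_{sr}=A_sA_r$, we get
\begin{equation}\label{eq_cocycle2}
A_{sr}U_\phi(x_B+ry)=A_sU_{\phi_{B,r^2}}(y)\,A_rU_\phi(x_B).
\end{equation}

\subsection{From counting to lattices}

\begin{lem}\label{lem_count}
Let $B\subset K$ be a cube of side $r$, and let $\delta>0$. Suppose that $0<\rho\le r$ and $\rho^2\sup_B|D^2\phi|\lesssim\delta/Q$. Put $G(x)=\Delta(Q,Q\rho,\delta)U_\phi(x)$. Then
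\[
|E(B)|\lesssim\delta^cQ^{m+1}\int_B\alpha_+\big(G(x)\Z^d\big)\,dx.
\]
\end{lem}

\begin{proof}
By \eqref{eq_distort} we may decrease $\rho$ by a factor of at most $2$, so that $B$ is tiled by cubes $\theta$ of side $\rho$. Fix such a cube and put $\psi=\phi_{\theta,\delta/Q}$. Then $\|\psi\|_{C^1}\lesssim1$.

Consider the linear map
\[
\mathcal L(q,a,b)=\Big(\frac qQ,\ \frac{a-qx_\theta}{Q\rho},\ \frac{b-q\phi(x_\theta)-D\phi(x_\theta)(a-qx_\theta)}\delta\Big).
\]
It sends the region counted by $N(\theta)$ to
\[
\Omega=\{(t,\,ty,\,z+t\psi(y)):\ 0<t\le1,\ y\in[0,1)^m,\ z\in[-1,1]^c\}.
\]
This set lies in a ball of bounded radius. Its boundary is contained in the image of the boundary of a box under a map with bounded Lipschitz constant. Hence the $\eta$-neighbourhood of $\partial\Omega$ has volume $O(\eta)$ for $\eta\lesssim1$.

We have $\xi\cdot p=G(x_\theta)\xi\cdot\mathcal Lp$ for all $\xi,p\in\R^d$. So the lattice dual to $\mathcal L\Z^d$ is $G(x_\theta)\Z^d$. Also $\det\mathcal L=(\delta^cQ^{m+1}\rho^m)^{-1}$. Lemma \ref{lem_lattice} now gives
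\[
|E(\theta)|\lesssim\delta^cQ^{m+1}|\theta|\,\alpha_+\big(G(x_\theta)\Z^d\big).
\]
By \eqref{eq_cocycle}, $G(x_\theta+\rho y)=U_\psi(y)G(x_\theta)$, and $U_\psi(y)^{\pm1}$ are bounded. Thus $\alpha_+(G(x)\Z^d)$ is constant on $\theta$ up to bounded factors. Summing over $\theta$ finishes the proof.
\end{proof}

\subsection{Theorem \ref{thm_uniform} implies Theorem \ref{thm_conj}}
Suppose first that $\delta^cQ\ge1$. Put
\[
\rho=(\delta/Q)^{1/2}\ge Q^{-1},\qquad T=(\delta^cQ)^{\frac1{c+1}}\ge1.
\]
Then $\Delta(Q,Q\rho,\delta)=TA_\rho$. Lemma \ref{lem_count} and \eqref{eq_distort} give
\[
|E(K)|\lesssim\delta^cQ^{m+1}T^{-1}\int_K\alpha\big(A_\rho U_\phi(x)\Z^d\big)\,dx.
\]
Let $r$ be the side of $K$. By \eqref{eq_cocycle2}, the integral is of the form in Theorem \ref{thm_uniform}, with the fixed map $\phi_{K,r^2}$, the fixed lattice $A_rU_\phi(x_K)\Z^d$ and the scale $\rho/r$. It is therefore $O(Q^\eps)$, which proves \eqref{eq_main} in this case.

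If $\delta^cQ<1$, then $V\lesssim Q^m$ and $N(Q,\delta)\le N(Q,Q^{-1/c})\lesssim Q^{m+\eps}$. So \eqref{eq_main} holds again. The last two assertions of the theorem follow by applying \eqref{eq_main} with a smaller $\eps$. \qed

\subsection{Proof of Corollary \ref{cor_dim}}
Since $s>mc/(c+1)$, there is $\tau_0<1/c$ with $(1+\tau_0)(s+c)>n+1$. Replacing $\Psi$ by $\max(\Psi,q^{-\tau_0})$ enlarges $\mathcal S(\Psi)$ and keeps the series convergent. So we may assume that $\Psi(q)\ge q^{-\tau_0}$. By monotonicity,
\begin{equation}\label{eq_series}
\sum_{Q=2^i}\Psi(Q)^cQ^{m+1}\big(\Psi(Q)/Q\big)^s<\infty.
\end{equation}

The points where $\phi$ is not $2$-nondegenerate form the zero set of a nonzero analytic function. At each zero, some derivative of this function vanishes and has nonzero gradient. So the zero set is covered by countably many compact pieces of smooth hypersurfaces of $\R^m$. Its complement is covered by countably many compact sets, each interior to a cube to which Theorem \ref{thm_conj} applies.

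Let $Z$ be a set of either kind. Suppose that $x\in Z$ and $|q(x,\phi(x))-(a,b)|_\infty<\Psi(q)$ with $Q\le q<2Q$. Then $|x-a/q|\lesssim\Psi(Q)/Q$ and $|q\phi(a/q)-b|\lesssim\Psi(Q)$.

If $Z$ is of the first kind, there are $O(Q^m)$ possible pairs $(q,a)$. If $Z$ is of the second kind, Theorem \ref{thm_conj} bounds their number. In both cases the number is $O(\Psi(Q)^cQ^{m+1})$, because $\Psi(Q)\ge Q^{-\tau_0}$. The tails of \eqref{eq_series} now show that the part of $\mathcal M\cap\mathcal S(\Psi)$ above $Z$ is $\mathcal H^s$-null.

Taking $\Psi(q)=q^{-\tau}$ gives the upper bound in \eqref{eq_dim}. The lower bound is proved in \cite{Ber} for $1/n<\tau<1/c$ and every analytic nondegenerate manifold. For $\tau=1/n$ it follows from Dirichlet's theorem. \qed

\section{Hypersurfaces with flat points}\label{sec_flat}

In this section $c=1$, so that $A_s=\Delta(s^{-1},1,s)$. For a cube $B$ of side $r\ge1/Q$ and for $\delta\lesssim1$, we have the trivial bound
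\begin{equation}\label{eq_trivial}
|E(B)|\le N(B)+V(B)\lesssim Q^{m+1}r^m.
\end{equation}

\subsection{Curved cubes}

\begin{prop}\label{prop_curved}
Suppose that $\|\phi\|_{C^2}\lesssim1$. Let $B\subset K$ be a cube of side $r\ge1/Q$ on which $|D^2\phi|\approx\sigma$ and $r|D^3\phi|\lesssim\sigma$, where $\sigma>0$. Then for $0\le\delta\lesssim1$,
\[
|E(B)|\lesssim_\eps Q^{m+1+\eps}\,r^{m-1}\Big(\Big(\frac\delta{Q\sigma}\Big)^{\frac12}+\frac1Q\Big).
\]
\end{prop}

\begin{proof}
Put $\rho=(\delta/(Q\sigma))^{1/2}$. If $\rho>r$, the claim follows from \eqref{eq_trivial}.

Suppose next that $1/Q\le\rho\le r$. The map $\psi=\phi_{B,\sigma r^2}$ satisfies $\|\psi\|_{C^3}\lesssim1$ and $|D^2\psi|\gtrsim1$. By the Arzel\`a--Ascoli theorem, it belongs to a fixed class $\mathcal F$ as in Theorem \ref{thm_uniform}. By \eqref{eq_cocycle},
\[
\Delta(Q,Q\rho,\delta)U_\phi(x_B+ry)\Z^d=Q\rho\cdot A_{\rho/r}U_\psi(y)\Lambda_B,
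\]
where $\Lambda_B=\Delta(r^{-1},1,\sigma r)U_\phi(x_B)\Z^d$. The last diagonal matrix contracts only one coordinate, and $\sigma r\lesssim1$. Hence $\alpha(\Lambda_B)\lesssim(\sigma r)^{-1}$. Since $Q\rho\ge1$, Lemma \ref{lem_count}, \eqref{eq_distort} and Theorem \ref{thm_uniform} give
\[
|E(B)|\lesssim\delta Q^{m+1}\cdot\frac{r^m}{Q\rho}\cdot\frac{Q^\eps}{\sigma r}=Q^{m+1+\eps}r^{m-1}\rho.
\]

Finally, suppose that $\rho<1/Q$, that is, $\delta<\sigma/Q$. Increasing $\delta$ to $\sigma/Q$ increases both $N(B)$ and $V(B)$. For this larger value we have $V(B)\lesssim Q^mr^m$, and the previous case gives $N(B)\lesssim Q^{m+\eps}r^{m-1}$.
\end{proof}

\subsection{A uniform covering lemma}

\begin{lem}\label{lem_cover}
Let $K_0$ be a cube with side between $1/Q$ and $1$, and let $0<\sigma\le1$. Let $p$ be a polynomial of degree at most $\nu$ with $|D^2p|\lesssim1$ on $K_0$. Then $K_0$ has a partition into cubes $B$ of sides $r_B\ge1/Q$, each of which is
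\begin{enumerate}
\item \emph{flat}: $\sup_B|D^2p|\le\sigma/2$; or
\item \emph{curved}: $\sigma/2<\sup_B|D^2p|\le2\inf_B|D^2p|$; or
\item \emph{small}: $r_B<2/Q$.
\end{enumerate}
Moreover, $\sum_Br_B^{m-1}\lesssim_\nu\log Q\,\log(2/\sigma)$.
\end{lem}

\begin{proof}
Subdivide $K_0$ dyadically, stopping at a cube as soon as it is of one of the three kinds. We use the Hilbert--Schmidt norm, so that $F=|D^2p|^2$ is a polynomial.

Suppose that a cube $B$ of side $r$ is subdivided, and let $S=\sup_BF$. Then $S>\sigma^2/4$ and $\inf_BF<S/4$. All norms on the space of polynomials of bounded degree modulo constants are equivalent, so $\int_B|\nabla F|\gtrsim_\nu Sr^{m-1}$. Since $F+\sigma^2\le5S$ on $B$, it follows that
\[
\int_B|\nabla\log(F+\sigma^2)|\gtrsim_\nu r^{m-1}.
\]

On each axis-parallel line, $\log(F+\sigma^2)$ has $O_\nu(1)$ intervals of monotonicity. Therefore
\[
\int_{K_0}|\nabla\log(F+\sigma^2)|\lesssim_\nu\log(2/\sigma).
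\]
So at most $O_\nu(r^{1-m}\log(2/\sigma))$ cubes of side $r$ are subdivided. Every cube of the partition is either $K_0$ or a child of a subdivided cube. There are $O(\log Q)$ possible sides, and the bound follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm_flat}}
We may assume that $\eps$ is small. Partition $K$ into $O(Q^{m\eps})$ cubes $K_0$ of side $\approx Q^{-\eps}$. Choose $\nu$ with $\eps(\nu-2)\ge L+1$, and let $p$ be the Taylor polynomial of $\phi$ of degree $\nu$ at the centre of $K_0$. For large $Q$,
\[
|D^2(\phi-p)|+|D^3(\phi-p)|\le\sigma/8\qquad\text{on }K_0.
\]
Apply Lemma \ref{lem_cover} on each $K_0$, and consider the three kinds of cubes in turn.

The flat cubes lie in $\{|D^2\phi|\le\sigma\}$. By \eqref{eq_trivial}, together they contribute at most a constant times the last term of \eqref{eq_flat}.

A small cube contributes $O(Q^mr_B^{m-1})$, again by \eqref{eq_trivial}.

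On a curved cube, put $\sigma_B=\inf_B|D^2p|\ge\sigma/4$. Then $|D^2\phi|\approx\sigma_B$ on $B$. Markov's inequality for $D^2p$ gives $r_B|D^3\phi|\lesssim_\nu\sigma_B$. So Proposition \ref{prop_curved} applies with $\sigma_B$ in place of $\sigma$.

The sum of $r_B^{m-1}$ over all cubes is $O(Q^{m\eps}\log^2Q)$. After renaming $\eps$, we obtain \eqref{eq_flat}.

For (2), the case $k=2$ is contained in Theorem \ref{thm_conj}, so let $k\ge3$. Near each point of $\overline K$ there are a direction $v$ and an integer $2\le\ell\le k$ such that $|\partial_v^\ell\phi|\gtrsim1$. We use the van der Corput sublevel estimate (see \cite{CCW}): if $|f^{(i)}|\ge1$ on an interval and $i\ge1$, then $|\{|f|\le\eta\}|\lesssim_i\eta^{1/i}$. Applying it to $\partial_v^2\phi$ on lines parallel to $v$, we get
\[
|\{|D^2\phi|\le\sigma\}|\lesssim\sigma^{1/(k-2)}.
\]
Now put $t=\max(\delta/Q,Q^{-k})$, and take $\sigma=t^{1-2/k}$ and $L=k$ in \eqref{eq_flat}. This gives \eqref{eq_type}. \qed

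\medskip
{\it Remark.} Proposition \ref{prop_curved} gives more when the flat set is small. Suppose that $|D^2\phi(x)|\approx|x|^{k-2}$ and $|D^3\phi(x)|\lesssim|x|^{k-3}$ on $[0,1]^m\setminus\{0\}$. Use \eqref{eq_trivial} on a cube of side $\approx t^{1/k}$ at the origin, and Proposition \ref{prop_curved} on the Whitney cubes outside it. Then \eqref{eq_type} holds with $\min(1/2,m/k)$ in place of $1/k$. This is the type of flat point studied in \cite{ST}, but here the Gaussian curvature may also vanish elsewhere.

\section{Ingredients of the proof of Theorem \ref{thm_uniform}}\label{sec_ingredients}

\subsection{A single sublattice and a quadratic map}

\begin{prop}\label{prop_quadratic}
Let $\mathcal Q$ be a compact set of $2$-nondegenerate homogeneous quadratic maps $\R^m\to\R^c$. For all $\Phi\in\mathcal Q$, $M\ge2$, $1\le j\le d$ and all nonzero decomposable $w\in\bigwedge^j\R^d$,
\[
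\int_{[0,1]^m}\frac{dy}{\|A_{1/M}U_\Phi(y)w\|}\lesssim_{\mathcal Q}\frac{(\log M)^2}{\|w\|}.
\]
\end{prop}

This is proved in Section \ref{sec_quadratic}.

\subsection{From one sublattice to all}
The second ingredient is a version of the argument in \cite[Section 5]{EMM}. For $\omega\ge1$, define
\[
f_\omega(\Lambda)=\max_{0\le j\le d}\omega^{-j(d-j)}\alpha_j(\Lambda).
\]
Note that $1\le f_\omega\le\alpha\le\omega^{d^2}f_\omega$.

\begin{lem}\label{lem_emm}
Let $(g_y)_{y\in[0,1]^m}$ be a continuous family of invertible matrices with $\max(1,\|g_y^{-1}\|)^d\le\omega$. Let $C_0\ge1$, and suppose that $\int\|g_yw\|^{-1}dy\le C_0\|w\|^{-1}$ for every nonzero decomposable $w$. Then for every lattice $\Lambda$,
\[
\int_{[0,1]^m}f_\omega(g_y\Lambda)\,dy\le2(d+1)C_0\,f_\omega(\Lambda).
\]
\end{lem}

\begin{proof}
Fix $1\le j\le d$. Let $W$ be a primitive sublattice of rank $j$ with least covolume, and let $w$ be the wedge product of a basis of $W$.

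Let $W'\ne W$ be another primitive sublattice of rank $j$. Then $W\cap W'$ and $W+W'$ have ranks $j-i$ and $j+i$ for some $i\ge1$. By (F3) in Section \ref{sec_appendix},
\[
(\det W')^{-2}\le(\det W\det W')^{-1}\le\alpha_{j-i}(\Lambda)\alpha_{j+i}(\Lambda)\le\omega^{2j(d-j)-2i^2}f_\omega(\Lambda)^2.
\]
It follows that
\[
(\det g_yW')^{-1}\le\omega\,(\det W')^{-1}\le\omega^{j(d-j)}f_\omega(\Lambda).
\]
Therefore
\[
\omega^{-j(d-j)}\alpha_j(g_y\Lambda)\le\omega^{-j(d-j)}\|g_yw\|^{-1}+f_\omega(\Lambda).
\]
Since $\|w\|^{-1}=\alpha_j(\Lambda)$, the right side has integral at most $(C_0+1)f_\omega(\Lambda)$. The term $j=0$ equals $1\le f_\omega(\Lambda)$. Summing over $j$ proves the lemma.
\end{proof}

\section{Proof of the uniform lattice theorem}\label{sec_uniform}

Let $M=M(\mathcal F,\eps)\geq2$ be a large integer, to be chosen at the end. Constants in this section may depend on $\mathcal F$. They are independent of $M$ unless we indicate otherwise.

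The maps $y\mapsto\frac12D^2\psi(x)(y,y)$, with $\psi\in\mathcal F$ and $x\in[0,1]^m$, form a compact set $\mathcal Q$ as in Proposition \ref{prop_quadratic}. Choose $\omega=\omega(M)$ so that the norm condition in Lemma \ref{lem_emm} holds for all matrices $A_{1/M}U_\Phi(y)$ with $\Phi\in\mathcal Q$. Write $f=f_\omega$. The two ingredients give, for every lattice $\Lambda'$,
\begin{equation}\label{eq_step}
\int_{[0,1]^m}f\big(A_{1/M}U_\Phi(y)\Lambda'\big)\,dy\lesssim(\log M)^2f(\Lambda').
\end{equation}
By \eqref{eq_distort}, we also have
\begin{equation}\label{eq_fdistort}
f(g\Lambda')\le\max(1,\|g^{-1}\|)^df(\Lambda').
\end{equation}
Fix $\psi\in\mathcal F$ and $\Lambda$, and define
\[
J(r)=\int_{[0,1]^m}f\big(A_rU_\psi(x)\Lambda\big)\,dx.
\]

\subsection{Quadratic approximation}
Let $B$ be a cube of side $r$, and put $\Phi_B(y)=\frac12D^2\psi(x_B)(y,y)$. The second derivatives of the members of $\mathcal F$ are equicontinuous. Hence $\|\psi_{B,r^2}-\Phi_B\|_{C^1}\to0$ as $r\to0$, uniformly in $B$ and $\psi$. So there is $r_0=M^{-i_0}$, depending only on $M$ and $\mathcal F$, such that for $r\le r_0$,
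\[
\big\|U_{\psi_{B,r^2}}(y)U_{\Phi_B}(y)^{-1}-I\big\|\le\tfrac12M^{-2}.
\]
Conjugation by $A_{1/M}$ increases norms by a factor of at most $M^2$. Thus
\[
A_{1/M}U_{\psi_{B,r^2}}(y)=(I+\mathcal E)A_{1/M}U_{\Phi_B}(y),\qquad\|\mathcal E\|\le\tfrac12.
\]
By \eqref{eq_fdistort}, the estimate \eqref{eq_step} remains true with $\psi_{B,r^2}$ in place of $\Phi$.

\subsection{Rescaling}
Let $r=M^{-i}\le r_0$, and tile $[0,1)^m$ by cubes $B$ of side $r$. Put $\Lambda_B=A_rU_\psi(x_B)\Lambda$. By \eqref{eq_cocycle2} and the previous subsection,
\begin{align*}
J(r/M)&=\sum_B|B|\int_{[0,1]^m}f\big(A_{1/M}U_{\psi_{B,r^2}}(y)\Lambda_B\big)\,dy\\
&\lesssim(\log M)^2\sum_B|B|f(\Lambda_B).
\end{align*}
Now use \eqref{eq_cocycle2} with $s=1$. The matrices $U_{\psi_{B,r^2}}(y)^{\pm1}$ are bounded, so $f(\Lambda_B)\approx f(A_rU_\psi(x)\Lambda)$ for $x\in B$. We conclude that
\begin{equation}\label{eq_boot}
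J(r/M)\le C(\log M)^2J(r),
\end{equation}
where $C$ depends only on $\mathcal F$.

\subsection{Induction on scales}
Choose $M$ so that $C(\log M)^2\le M^\eps$. For $r\ge r_0$, \eqref{eq_fdistort} gives $J(r)\lesssim_Mf(\Lambda)$. Iterating \eqref{eq_boot} gives $J(r)\lesssim_Mr^{-\eps}f(\Lambda)$ whenever $r$ is a negative power of $M$. By \eqref{eq_fdistort}, the same bound holds for all $0<r\le1$. Since $\alpha\approx_Mf$, Theorem \ref{thm_uniform} follows. \qed

\section{Quadratic maps}\label{sec_quadratic}

It remains to prove Proposition \ref{prop_quadratic}.

\subsection{Stable sublevel estimates}

\begin{lem}\label{lem_sublevel}
Let $F_0$ be a nonzero polynomial of degree at most $2$ on $\R^m$. The following bounds hold uniformly for $0<\eta\le1$ and for all polynomials $F$ of degree at most $d+1$ that are close enough to $F_0$.
\begin{enumerate}
\item If $F_0$ is affine, or if $D^2F_0$ has rank at least $2$, then
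\[
\int_{[0,1]^m}\frac{dy}{\eta+|F(y)|}\lesssim\log^2(2/\eta).
\]
\item If $D^2F_0\neq0$, then the same integral is $O(\eta^{-1/2})$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S(\eta)=|\{y\in[0,1]^m:|F(y)|\le\eta\}|$. By dyadic summation, it suffices to prove $S(\eta)\lesssim\eta\log(2/\eta)$ in case (1) and $S(\eta)\lesssim\eta^{1/2}$ in case (2).

If $F_0$ is affine, then either $F$ or one of its first partial derivatives is bounded away from zero on the cube. So $S(\eta)\lesssim\eta$. In case (2), some $\partial_v^2F$ is bounded away from zero, and the van der Corput sublevel estimate applies.

Suppose that $D^2F_0$ has rank at least $2$. Choose a $2$-plane on which it is nondegenerate, and slice the cube by translates of this plane. Each slice is convex, and the Hessian of $F$ along it is close to a fixed invertible matrix. So the gradient $\nabla'F$ along the slice is bi-Lipschitz. In particular, the set $\{|\nabla'F|\le s\}$ in the slice has diameter $O(s)$.

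Where $s/2<|\nabla'F|\le s$, one of the two partial derivatives has absolute value at least $s/4$. Since $F$ has bounded degree, each line in the corresponding direction meets the set where this holds and $|F|\le\eta$ in length $O(\eta/s)$. This part of the sublevel set therefore has area $O(\eta)$. The part where $|\nabla'F|\le\eta^{1/2}$ also has area $O(\eta)$. Now sum over dyadic $s$ with $\eta^{1/2}\le s\lesssim1$, and integrate over the slices.
\end{proof}

\subsection{A reduction}
Put $H=M^{2/(c+1)}$. Then
\[
A_{1/M}=\Delta\big(H^c,H^{(c-1)/2},H^{-1}\big).
\]
We may assume that $\|w\|=1$. The set of pairs $(\Phi,w)$ is then compact. So it suffices to prove the estimate uniformly in a neighbourhood of each pair $(\Phi_0,w_0)$, where the neighbourhood does not depend on $M$.

Write $w=\xi^1\wedge\dots\wedge\xi^j$. The coordinates of $U_\Phi(y)w$ are the $j\times j$ minors of the matrix with columns
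\[
\big(P_{\xi^i}(y),\ \nabla P_{\xi^i}(y),\ (\xi^i)''\big),\qquad1\le i\le j,
\]
where $P_\xi$ is formed with $\Phi$. We call the three groups of rows the \emph{value row}, the \emph{gradient rows} and the \emph{normal rows}. The minors are polynomials in $y$ of degree at most $d+1$, and they depend continuously on $(\Phi,w)$.

There are only $c$ normal rows. Hence $A_{1/M}$ multiplies every minor by at least $H^{-c}$, and it multiplies every minor containing the value row by at least $1$. Also $\|U_\Phi(y)w\|\approx1$. Therefore, if $F$ is a fixed linear combination of minors containing the value row, then
\begin{equation}\label{eq_lower}
\|A_{1/M}U_\Phi(y)w\|\gtrsim H^{-c}+|F(y)|.
\end{equation}
By Lemma \ref{lem_sublevel}(1), we are done if there is such a combination whose value $F_0$ at $(\Phi_0,w_0)$ is either a nonzero affine function or a quadratic with Hessian of rank at least $2$.

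\subsection{Choosing the minor}
Let $W\subset\R^d$ be the subspace determined by $w_0$. We identify it with the space of polynomials $P_\xi$, $\xi\in W$, formed with $\Phi_0$. By $2$-nondegeneracy, $P_\xi$ is affine exactly when $\xi''=0$. A change of basis in $W$ multiplies all minors by the same nonzero constant.

\subsubsection{$W$ contains a nonzero affine function}
Choose a basis of $W$ that begins with a basis $P_1,\dots,P_i$ of its affine members. The remaining $j-i$ vectors have independent normal parts. So some $j-i$ normal rows have a nonzero minor on those columns.

Take these rows, together with the value row and $i-1$ gradient rows. The resulting matrix is block triangular. Its determinant is a nonzero constant times
\[
F_1(y)=\det\big(P_h(y),\partial_{l_2}P_h,\dots,\partial_{l_i}P_h\big)_{1\le h\le i},
\]
which is an affine function of $y$.

If $W$ contains the constants, take $P_1=1$. The gradients of $P_2,\dots,P_i$ are then independent, and a suitable choice of $l_2,\dots,l_i$ makes $F_1$ a nonzero constant.

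Otherwise the gradients of $P_1,\dots,P_i$ are independent. Choose $l_1,\dots,l_i$ so that their minor is nonzero. This minor equals $\partial_{l_1}F_1$.

In both cases $F_1$ is a nonzero affine function, as required.

\subsubsection{$W$ contains no nonzero affine function, and $j\ge2$}
Now $\xi\mapsto\xi''$ is injective on $W$. Choose $j$ normal rows and a basis $P_1,\dots,P_j$ of $W$ for which the corresponding block is the identity. Replacing the $h$-th of these rows by the value row gives the minor $\pm P_h(y)$. So every member of $W$ is a linear combination of minors containing the value row.

The Hessians of $P_1$ and $P_2$ are linearly independent. If neither has rank at least $2$, they are $\pm v_1v_1^{\top}$ and $\pm v_2v_2^{\top}$, where $v_1$ and $v_2$ are not parallel. Their sum then has rank $2$. So one of $P_1$, $P_2$ and $P_1+P_2$ can serve as $F_0$.

\subsubsection{$W$ is spanned by one polynomial, which is not affine}
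In this case $w=\xi$ is a vector, and we can do better than \eqref{eq_lower}:
\[
\|A_{1/M}U_\Phi(y)\xi\|\gtrsim H^{-1}+H^c|P_\xi(y)|.
\]
By Lemma \ref{lem_sublevel}(2) with $\eta=H^{-c-1}$, the integral in Proposition \ref{prop_quadratic} is at most a constant times
\[
H^{-c}H^{(c+1)/2}=H^{(1-c)/2}\le1.
\]
This completes the proof of Proposition \ref{prop_quadratic}. \qed

\section{Appendix}\label{sec_appendix}

We use four standard facts about a lattice $\Lambda\subset\R^d$ and its dual $\Lambda^*$; see \cite{Cas,Sch} and \cite[Sections 3 and 5]{EMM}. The zero lattice has covolume $1$ by convention.
\begin{enumerate}
\item[(F1)] A ball of bounded radius contains $O(\alpha(\Lambda))$ points of $\Lambda$.
\item[(F2)] $\alpha_j(\Lambda)=\alpha_{d-j}(\Lambda^*)/\det\Lambda$ for $0\le j\le d$.
\item[(F3)] $\det(W\cap W')\det(W+W')\le\det W\det W'$ for primitive sublattices $W,W'$.
\item[(F4)] The covering radius of $\Lambda$ is $O(\alpha_1(\Lambda^*))$.
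\end{enumerate}

\begin{lem}\label{lem_lattice}
Let $\Omega\subset\R^d$ be a measurable set contained in a ball of bounded radius. Suppose that the $\eta$-neighbourhood of $\partial\Omega$ has volume $O(\eta)$ for $\eta\lesssim1$. Then for every lattice $\Lambda$,
\[
\Big|\#(\Lambda\cap\Omega)-\frac{|\Omega|}{\det\Lambda}\Big|\lesssim\frac{\alpha_+(\Lambda^*)}{\det\Lambda}.
\]
\end{lem}

\begin{proof}
Suppose that $\alpha_1(\Lambda^*)\le1$. By (F4), the Voronoi cells of $\Lambda$ have diameter $O(\alpha_1(\Lambda^*))$. The union of the cells centred in $\Omega$ therefore differs from $\Omega$ only within this distance of $\partial\Omega$. Comparing volumes gives the claim.

Suppose instead that $\alpha_1(\Lambda^*)>1$. Then $\alpha(\Lambda^*)=\alpha_+(\Lambda^*)>1$. By (F1) and (F2), both terms on the left are $O(\alpha(\Lambda^*)/\det\Lambda)$.
\end{proof}

\end{document}
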